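\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\oti}{\otimes}
\newcommand{\vt}{\vartheta}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Abelian group actions on injective factors]{Classification of actions of locally compact abelian groups on injective factors}
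\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To an action of a locally compact abelian group on a factor we attach an isotropic subgroup $S$ of a quadratic group and an ergodic action of $\wh S$ on a measure space. For injective factors of any type, with no outerness assumption, this pair is a complete cocycle conjugacy invariant unless $S$ is Lagrangian. In the Lagrangian case it is complete after tensoring with the trivial action on the injective type II$_1$ factor. We also determine which pairs occur on infinite factors.
\end{abstract}
\maketitle

\section{Introduction}
Our goal is to describe the actions of a locally compact abelian group on injective factors by data from classical ergodic theory. This includes flows on factors of type III.

Complete classifications are available for discrete amenable groups \cite{Oc,KtST} and for compact abelian groups \cite{JT,KT}. Masuda and Tomatsu \cite{MT1} treated minimal actions of compact Kac algebras whose duals are approximately inner and centrally free. Less is known for groups which are neither discrete nor compact. Actions of abelian groups with the Rohlin property were classified in \cite{MT2,Sh}, and strictly outer actions of amenable groups with a compact open subgroup on the injective type II$_1$ factor $R$ in \cite{Ni}. Flows on $R$ were classified by Kawahigashi \cite{Ka}, up to stable conjugacy, when the Connes spectrum is not full, and recently by Houdayer and Marrakchi \cite{HM} when it is full.

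The work \cite{HM} is the closest to this one. It shows that, for a trace preserving action of an abelian group on a factor, the spectrum of the relative commutant in the crossed product satisfies a resonance condition. For the group $\R$ this condition leaves few possibilities. We show that for every abelian group the relative commutant is a cocycle twist of a \emph{commutative} algebra. The resulting ergodic action contains the flow of weights and the Connes--Takesaki module, and it classifies the given action (Theorem \ref{main}). The finite model for this picture is the correspondence between commutative algebras and isotropic subgroups in pointed braided categories; see \cite{DGNO}.

Two limitations should be stated. In the Lagrangian case there are actions which do not absorb $\id_R$, and we classify them only after tensoring with $\id_R$. The explicit invariant also requires an abelian group, although the analytic step (Theorem \ref{stable}) only needs amenability.

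We use no Rohlin towers, and work instead with equivariant bimodules in the sense of \cite{DR}. Approximate embeddings come from Connes' level set argument \cite{Co}. They are compared by Dixmier averaging, whose role in bicentralizer problems was established by Marrakchi \cite{Ma}, and by Haagerup's theorem on $\delta$-related vectors \cite{Ha}. The commutation relation in \S\ref{structure} is the braided commutativity of \cite{ET}.

The results are stated in \S\ref{results}, and \S\ref{prelim} collects the facts on bimodules. In \S\ref{class} we show that the relative commutant classifies actions up to $\id_R$. In \S\ref{structure} we determine its structure and construct model actions. In \S\ref{split} we split off $\id_R$.

\section{Notations and main theorem}\label{results}
Von Neumann algebras other than ultrapowers have separable preduals, groups are locally compact and second countable, and actions are continuous. We put $R_{0,1}=R\oti B(\ell^2)$, and $R_\infty$ is the injective factor of type III$_1$. Cocycle conjugacy is written $\sim$.

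\subsection{Systems}
Fix a group $H$ and a continuous homomorphism $\chi\colon H\to(0,\infty)$. A \emph{system} is a von Neumann algebra $M$ with a faithful normal semifinite trace $\tau$ and an action $\alpha$ of $H$ such that $\tau\circ\alpha_s=\chi(s)\tau$. It is \emph{centrally ergodic} if $Z(M)^\alpha=\mathbb C$. We write
\[
P_M=M\rtimes_\alpha H=M\vee\{\lambda_s\}'',\qquad \cZ_M=M'\cap P_M .
\]
The algebra $\cZ_M$ is invariant under $\gamma_s=\Ad\lambda_s$ and under the dual coaction $\delta$, given by $\delta(x\lambda_s)=x\lambda_s\oti\lambda_s$. The triple $(\cZ_M,\gamma,\delta)$ is a cocycle conjugacy invariant. It does not change when $M$ is tensored with a factor carrying the trivial action.

An action $\alpha$ of a group $G$ on an infinite factor $M$ gives the \emph{core system}. Here $H=G\times\R$ and $\chi(g,s)=e^{-s}$, and $(g,s)$ acts on the core $\wt M$ by $\wt\alpha_g\theta_s$, where $\wt\alpha$ is the canonical extension and $\theta$ is the dual flow.

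\subsection{The invariant}
Let $H$ be abelian and put $E=H\times\wh H$. For $a=(t_a,p_a)\in E$ we write $\chi(a)=\chi(t_a)$. The pairing
\[
\langle a,b\rangle=p_a(t_b)\,p_b(t_a)
\]
identifies $E$ with its dual. The group $E$ acts on $P_M$ by $\vt_a=\gamma_{t_a}\wh\alpha_{p_a}$, where $\wh\alpha_p(x\lambda_s)=p(s)x\lambda_s$. This action encodes $\gamma$ and $\delta$.

A closed subgroup $S\subset E$ is \emph{isotropic} if $p_x(t_x)=\chi(x)=1$ for all $x\in S$. Then $S\subset S^\perp$, and $S$ is \emph{Lagrangian} if $S=S^\perp$. A \emph{datum} is a pair $(S,Y)$, where $S$ is isotropic and $Y$ is a standard measure space with a faithful ergodic nonsingular action of $\wh S=E/S^\perp$. Two data are identified when the subgroups are equal and the actions on $L^\infty(Y)$ are conjugate.

On an isotropic $S$, the bicharacter $c(x,y)=p_y(t_x)$ is alternating. By Lemma \ref{cocycle} there is a Borel 2-cocycle $\sigma$ such that the generators of the twisted group von Neumann algebra $L_\sigma(S)$ satisfy $v_xv_y=\ov{c(x,y)}\,v_yv_x$. Let $\wh S$ act on $L_\sigma(S)$ by $\vt_k(v_x)=k(x)v_x$. If $\wh S$ acts on $B$ by $\vt$, the \emph{twist} of $B$ is
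\[
B^\sigma=\{b\in B\oti L_\sigma(S)\mid(\vt_k\oti\id)(b)=(\id\oti\vt_k)(b)\text{ for all }k\in\wh S\},
\]
with the action $\vt\oti\id$.

\begin{thm}\label{struct}
Let $H$ be abelian.
\begin{enumerate}
\item Let $M$ be a centrally ergodic system. The Arveson spectrum $S$ of $\vt$ on $\cZ_M$ is an isotropic subgroup, and $\cZ_M^\sigma=L^\infty(Y)$ for a datum $(S,Y)$. This datum determines $(\cZ_M,\vt)$.
\item Every datum comes from a properly infinite injective centrally ergodic system.
\end{enumerate}
\end{thm}

The datum $(S(\alpha),Y(\alpha))$ of an action $\alpha$ on an infinite factor is that of its core system. For an action of $G$ on $R$ we use instead the system $R$ itself, with $H=G$ and $\chi=1$.

\subsection{Main theorem}
\begin{thm}\label{main}
Let $G$ be abelian. Let $\alpha$ and $\beta$ be actions of $G$, either both on infinite injective factors or both on $R$.
\begin{enumerate}
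\item $\alpha\oti\id_R\sim\beta\oti\id_R$ if and only if $\alpha$ and $\beta$ have the same datum.
\item If $S(\alpha)$ is not Lagrangian, then $\alpha\sim\alpha\oti\id_R$. In this case $\alpha\sim\beta$ if and only if $\alpha$ and $\beta$ have the same datum.
\item A datum $(S,Y)$ for $H=G\times\R$ comes from an action on an infinite injective factor if and only if the subgroup $(\{0\}\times\R)\times\wh H$ of $E$ is ergodic on $Y$.
\end{enumerate}
\end{thm}

The exception in (2) is necessary. For a free ergodic action of $\Z$ on $X$, the dual action of $\T$ on $L^\infty(X)\rtimes\Z$ has a type I crossed product, so it cannot absorb $\id_R$.

For $G=\R$, give $E$ the coordinates $(t,s,p,r)$, where $(p,r)$ is the character $e^{2\pi i(pt+rs)}$. Theorem \ref{main} then reads as follows.

\begin{cor}
Flows on infinite injective factors are classified, up to tensoring with $\id_R$, by the following pairs: a closed subgroup $S\subset\{s=0\}\cong\R^3$ on which $pt$ is an integer, and a faithful action of $\wh S$ for which the subgroup $\{t=0\}$ of $E$ is ergodic. Tensoring is unnecessary unless $S=S_0\times\R$, where $S_0$ is a coordinate axis or a lattice of covolume one in the $(t,p)$-plane.
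\end{cor}

By \cite{HM}, a trace preserving outer flow with full Connes spectrum is strictly outer. This fails for $\R^2$.

\begin{cor}
There are continuum many cocycle conjugacy classes of trace preserving outer actions of $\R^2$ on $R_{0,1}$ with full Connes spectrum which are not strictly outer.
\end{cor}
\begin{proof}
Take $H=\R^2$, $\chi=1$, and the line $S=\{((r,0),p_r)\mid r\in\R\}$ with $p_r(t)=e^{irt_2}$. Let $Y$ be a weakly mixing flow and let $M$ be given by Theorem \ref{struct}(2). Since $c=1$ on $S$, we have $\cZ_M=L^\infty(Y)$. Both $H$ and $\wh H$ map onto $\wh S$, so $M$ and $P_M$ are factors. An inner $\alpha_t$ with $t\ne0$ would give a nontrivial eigenvalue of $\wh H$ on $\cZ_M$, so $\alpha$ is outer. In particular $M$ is not of type I. Nonconjugate flows $Y$ give actions which are not cocycle conjugate.
\end{proof}

Theorem \ref{main} follows from Theorem \ref{struct} and the next two results.

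\begin{thm}\label{stable}
Let $H$ be amenable, let $(M,\alpha)$ and $(N,\beta)$ be injective systems, and let $\kappa\colon(\cZ_M,\gamma,\delta)\to(\cZ_N,\gamma,\delta)$ be an isomorphism. Then $\kappa$ is induced by a trace preserving cocycle conjugacy from $\alpha\oti\id_{R_{0,1}}$ to $\beta\oti\id_{R_{0,1}}$.
\end{thm}

\begin{thm}\label{absorb}
Let $H$ be abelian and let $(M,\alpha)$ be an injective centrally ergodic system with $M^\alpha$ properly infinite. If $S$ is not Lagrangian, then $\alpha\sim\alpha\oti\id_R$.
\end{thm}

\noindent$\bullet$ \textit{Proof of Theorem \ref{main}.}
The data are invariants. For the converse and for (2), consider infinite factors first. Recall that $\alpha\sim\alpha\oti\id_{B(\ell^2)}$: use the cocycle $\sum_is_i\alpha_g(s_i^*)$, where the $s_i$ are isometries with $\sum s_is_i^*=1$.

A cocycle conjugacy of two core systems descends to the factors. Indeed, every $\theta$-cocycle is a coboundary \cite{CT}, so after an inner perturbation the cocycle is trivial on $\R$. The isomorphism then commutes with $\theta$, and the $G$-part of the cocycle is fixed by $\theta$. Hence (1) follows from Theorems \ref{struct} and \ref{stable}, and (2) from Theorem \ref{absorb}.

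For actions on $R$, these theorems give cocycle conjugacies of the form $\alpha'\oti\id_{B(\ell^2)}\sim\beta'\oti\id_{R_{0,1}}$, with $\alpha',\beta'$ acting on type II$_1$ factors. Compose with a trace scaling automorphism of $R_{0,1}$ and with an inner automorphism, so that $1\oti e_{11}$ is mapped to $1\oti1\oti e_{11}$. The cocycle commutes with this projection, and cutting down gives $\alpha'\sim\beta'\oti\id_R$.

For (3), realize the datum by a system and tensor it with $B(\ell^2)$. The $\R$-part scales the trace, so this system is the core of the $\R$-fixed algebra $M$, which is injective and properly infinite. The $G$-part preserves the trace and commutes with $\theta$, so it is the canonical extension of its restriction to $M$. For any core system, $Z(M)$ is the fixed algebra of $(\{0\}\times\R)\times\wh H$ in the relative commutant. Twisting is invertible by \eqref{twist} and commutes with taking fixed points. So $M$ is a factor exactly when this subgroup is ergodic on $Y$. \hfill$\Box$

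\section{Preliminaries}\label{prelim}
In \S\ref{prelim} and \S\ref{class} the group $H$ need not be abelian.

\subsection{Equivariant bimodules}
Let $(M,\alpha)$ and $(N,\beta)$ be systems. A \emph{bimodule} is a separable Hilbert space $K$ with commuting normal unital actions of $M$ on the left and $N$ on the right, and a unitary representation $U$ of $H$ such that $U_s(x\xi y)=\alpha_s(x)(U_s\xi)\beta_s(y)$. On $L^2(M)$ we take $U_sx=\chi(s)^{-1/2}\alpha_s(x)$.

Let $\cQ$ be the commutant of the right action on $K$, with its canonical trace $\Tr$. Let $\cP\subset\cQ$ be the commutant of both actions and of $U$. For a right $N$-linear operator $T$ between bimodules we put $T_s=U_sTU_s^*$. Then $\Tr(T_s)=\chi(s)\Tr(T)$ for $T\in\cQ_+$.

On $X_K=L^2(H;K)$ we have the multiplication operators $L^\infty(H)$ and
\[
(x\zeta y)(s)=x\zeta(s)\beta_s(y),\quad(\lambda_t\zeta)(s)=U_t\zeta(t^{-1}s),\quad(\rho_t\zeta)(s)=\Delta(t)^{1/2}\zeta(st).
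\]
The space $X_M=X_{L^2(M)}$ is the standard space of $P_M$, and $P_M'$ is generated by the right action and $\rho(H)$. Put $Q_M=P_M\vee L^\infty(H)$. There are two descriptions of $X_K$.
\begin{enumerate}
\item[(a)] $X_K=K\oti_NX_N$. An operator $b$ on $X_N$ commuting with the left action of $N$ gives an operator $1\oti b$ on $X_K$. These operators form the algebra $N^{\rm op}\oti B(L^2(H))$, acting through the right action on $K$.
\item[(b)] After the unitary $\zeta(s)\mapsto U_s^*\zeta(s)$ the right action is pointwise, and $Q_M$ becomes $M\oti B(L^2(H))$, acting through the left action on $K$. Thus $X_K$ is a normal $Q_M$-module and embeds in a multiple of $X_M$. This uses only the left action and $U$.
\end{enumerate}

Let $\cC_M=M'\cap Q_M$, the commutant of both actions of $M$ on $X_M$. It contains $L^\infty(H)$ and is normalized by $\lambda$ and $\rho$, and its $\Ad\rho$-fixed algebra is $\cZ_M$. By Landstad duality \cite[Chapter II]{NT}, $\cC_M=\cZ_M\vee L^\infty(H)$. Applying (b) to $K=X_M$ with $U=\lambda$ identifies $\cC_M$ with $\delta(\cZ_M)\vee(1\oti L^\infty(H))$.

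Hence an isomorphism of the triples $(\cZ,\gamma,\delta)$ extends to an isomorphism $\kappa\colon\cC_M\to\cC_N$ which fixes $L^\infty(H)$ and intertwines $\Ad\lambda$ and $\Ad\rho$. We call such a $\kappa$ an \emph{isomorphism of invariants}. A bimodule $K$ is \emph{$\kappa$-admissible} if every $b\in\cC_M$ acts on $X_K$ as $1\oti\kappa(b)$. It suffices to check this on $\cZ_M$.

\subsection{Coarse bimodules}
Call $K$ \emph{coarse} if both actions are faithful, $\cP'\cap\cQ=M$, and symmetrically $\cP'\cap M'=N^{\rm op}$.

Given an isomorphism of invariants $\kappa$, let $\cA$ be the commutant of $\{b\oti e_{11}+\kappa(b)\oti e_{22}\mid b\in\cC_M\}$ on $X_M\oplus X_N$. The projections $e_M,e_N\in\cA$ onto the two summands have central support $1$. Put
\[
C^\kappa=e_ML^2(\cA)e_N ,
\]
which is the relative tensor product of $X_M$ and $\ov{X_N}$ over $\cC_M^{\rm op}$; see \cite[\S IX.3]{Ta}. The left actions on $X_M$ and $X_N$ embed $M$ and $N$ in the corners of $\cA$. With the canonical implementation $U$ of $\Ad\lambda$, this makes $C^\kappa$ a bimodule. Its conjugate is $C^{\kappa^{-1}}$.

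\begin{lem}\label{coarse}
\begin{enumerate}
\item $C^\kappa$ and its multiples are coarse.
\item A coarse bimodule is admissible for some isomorphism of invariants.
\item If $K$ is $\kappa_1$-admissible, then $K\oti_NC^{\kappa_2}$ embeds in a multiple of $C^{\kappa_2\kappa_1}$.
\item For each $\kappa$, some $C^{\kappa'}$ is $\kappa$-admissible.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The right actions on $X_M$ and $X_N$ embed $M^{\rm op}$ and $N^{\rm op}$ in the corners of $\cA$. The resulting operators on $C^\kappa$ belong to $\cP$, and so does the canonical implementation of $\Ad\rho$. Let $T\in\cP'\cap\cQ$. It commutes with the right action of $N\vee N^{\rm op}=e_N\cA e_N$, so it is left multiplication by some $T_0\in e_M\cA e_M=\cC_M'$. The operator $T_0$ commutes with $M^{\rm op}$ and $\rho(H)$, hence $T_0\in P_M$. It also commutes with $L^\infty(H)$, hence $T_0\in M$. The other condition is symmetric, and passing to a multiple replaces $\cP$ by $\cP\oti B(\ell^2)$.

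(2) For $b\in\cC_N$, the operator $1\oti b$ commutes with $\cP$ and with the right action of $N$. By (b) and $\cP'\cap\cQ=M$, it lies in $Q_M$. It also commutes with $M$, so it lies in $\cC_M$. Conversely, by (a) and $\cP'\cap M'=N^{\rm op}$, each element of $\cC_M$ acts as $1\oti b$ with $b\in\cC_N$. The resulting isomorphism fixes $L^\infty(H)$. It intertwines $\Ad\lambda$ and $\Ad\rho$, since both sides are implemented by the operators $\lambda_t$ and $\rho_t$ on $X_K$.

(3) By associativity, $K\oti_NC^{\kappa_2}$ is obtained from $C^{\kappa_2}$ by replacing $X_N$ with $X_K$. By admissibility, $\cC_N$, $M$ and $\lambda$ all act on $X_K$ through $Q_M$. Now use the embedding in (b).

(4) Let the $N$-$N$ bimodule $C^{\id}$ be $\kappa_0$-admissible. It suffices to show that $C^\kappa$ is $\kappa_0\kappa$-admissible. Since $\cA$ commutes with $L^\infty(H)$, the algebra $\cA\vee\lambda(H)$ on $X_M\oplus X_N$ is a faithful copy of $\cA\rtimes H$. Thus, for $z\in\cZ_M$, the element $z\oplus\kappa(z)$ commutes with $\cA$ in $\cA\rtimes H$. Let it act on $X_K$, where $K=L^2(\cA)e_N=C^\kappa\oplus C^{\id}$. On the range of $e_N$ it agrees with $1\oti\kappa_0\kappa(z)$. Both operators commute with $\cA$, and $e_N$ has central support $1$. So they agree everywhere.
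\end{proof}

\subsection{Contractive vectors}
A vector $\xi\in K$ is \emph{contractive} if $\|x\xi\|\le\|x\|_2$ and $\|\xi y\|\le\|y\|_2$ for $x\in M$ and $y\in N$. Then $\xi_s=\chi(s)^{1/2}U_s\xi$ is contractive too. Let $V\colon L^2(N)\to K$ be the map $y\mapsto\xi y$, so that $V_s$ is the map $y\mapsto\xi_sy$. Define contractions $L_\xi\colon X_M\to X_K$, $R_\xi\colon X_N\to X_K$ and $I_\xi\colon X_M\to X_N$ by
\[
(L_\xi\zeta)(s)=\zeta(s)\xi_s,\qquad(R_\xi\eta)(s)=\xi\eta(s),\qquad I_\xi=R_\xi^*L_\xi .
\]
The map $L_\xi$ is $Q_M$-linear, and $R_\xi$ intertwines $b$ with $1\oti b$. The operator $I_\xi$ is decomposable, with fibres $I_\xi(s)x=V^*xV_s$. From this formula,
\begin{equation}\label{rules}
I_{\bar\xi}=I_\xi^*,\qquad I_{\xi\oti\eta}=I_\eta I_\xi,\qquad I_{\xi u}\zeta=u^*(I_\xi\zeta)u\quad(u\in U(N)).
\end{equation}
If $y=I_\xi(s)x$, then $\langle x\xi_s,\xi y\rangle=\langle x^*\xi,\xi_sy^*\rangle=\|y\|_2^2$. Hence
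\begin{equation}\label{defect}
\max\bigl(\|x\xi_s-\xi y\|^2,\ \|x^*\xi-\xi_sy^*\|^2\bigr)\le\|x\|_2^2-\|y\|_2^2 .
\end{equation}
A sequence $(\xi_n)$ of contractive vectors is \emph{asymptotically isometric} if $I_{\xi_n}^*I_{\xi_n}\to1$ strongly. It suffices to check that $\|I_{\xi_n}\zeta\|\to\|\zeta\|$ on a total set. Since $\|I_\xi(s)x\|_2\le\|x^*\xi\|$, such a sequence satisfies $\|x\xi_n\|\to\|x\|_2$ for $x\in M\cap L^2(M)$.

\section{Classification by the relative commutant}\label{class}
In this section $H$ is amenable and $M,N$ are injective.

\subsection{Existence}
\begin{prop}\label{exist}
If $M$ acts faithfully on $K$, then the $M$-$(N\oti R_{0,1})$ bimodule $K\oti L^2(R_{0,1})$ contains an asymptotically isometric sequence.
\end{prop}
\begin{proof}
Call $h\in L^1(\cQ)_+$ \emph{subtracial} if $\Tr(hx)\le\tau(x)$ for $x\in M_+$. Put $F_x(h,k)=\Tr(h^{1/2}xk^{1/2}x^*)$. This function is increasing, positively homogeneous and jointly concave in $(h,k)$ \cite{Ko}. For subtracial $h$, the map $x\mapsto F_x(h,h)$ is a quadratic form between $0$ and $\|x\|_2^2$.

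\textbf{Step 1.} For a compact set $\Omega\subset L^2(M)$ and $\varepsilon>0$, there is a subtracial $h^0$ with $F_x(h^0,h^0)>\|x\|_2^2-\varepsilon$ for $x\in\Omega$.

We may assume that $\Omega$ is a finite subset of $eMe$, where $\tau(e)<\infty$. Composing $\tau$ with a conditional expectation $e\cQ e\to eMe$ gives an $eMe$-central positive functional. By Day's convexity argument and the Powers--St\o rmer inequality, there is $h\in L^1(e\cQ e)_+$ such that $\|[x,h^{1/2}]\|_2$ for $x\in\Omega$ and $\|d-e\|_1$ are arbitrarily small. Here $d\in L^1(eMe)$ is the density of $\Tr(h\,\cdot)|_M$. Put $g=\max(d,e)^{-1/2}\in eMe$. Then $h^0=ghg$ is subtracial and $\|(e-g)h^{1/2}\|_2^2\le\|d-e\|_1$. So $(h^0)^{1/2}$ is close to $h^{1/2}$, and $h^0$ is as required.

\textbf{Step 2.} Fix a finite set $\Omega_0\subset M\cap L^2(M)$ and a compact set $D\subset H$. By amenability there is a probability density $f\in C_c(H)$ with $\|f(t^{-1}\cdot)-f\|_1<\varepsilon$ for $t\in D$. Apply Step 1 to $\{U_s^*x\mid x\in\Omega_0,\ s\in\operatorname{supp}f\}$, and put $h=\int f(s)h^0_s\,ds$. This is subtracial. Both $h$ and $h_t$ dominate $\int m(s)h^0_s\,ds$, where $m(s)=\min(f(s),f(t^{-1}s))$. Therefore, for $x\in\Omega_0$ and $t\in D$,
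\[
F_x(h,h_t)\ge\int m(s)F_{U_s^*x}(h^0,h^0)\,ds\ge\|x\|_2^2-\varepsilon(1+\|x\|_2^2).
\]

\textbf{Step 3.} Embed $L^\infty(0,\infty)$ in $R_{0,1}$ so that the trace is Lebesgue measure. Let $q\in\cQ\oti R_{0,1}$ be the projection $r\mapsto1_{(r,\infty)}(h)$. It has finite trace, and $(\Tr\oti\tau)(qx)=\Tr(hx)$ for $x\in M$. As $N\oti R_{0,1}$ is properly infinite, $q=VV^*$ for a right linear partial isometry $V$ on $L^2(N\oti R_{0,1})$. This $V$ comes from a contractive vector $\xi$.

Let $\mu$ be the measure on $(0,\infty)^2$ given by $\mu(A\times B)=\Tr(1_A(h)x1_B(h_t)x^*)$. Then
\[
w:=\|I_\xi(t)x\|_2^2=\int\min(a,b)\,d\mu,\qquad F_x(h,h_t)=\int\sqrt{ab}\,d\mu ,
\]
and $\int(a+b)\,d\mu\le2\|x\|_2^2$. Since $ab=\min(a,b)\max(a,b)$, the Cauchy--Schwarz inequality gives $F_x(h,h_t)^2\le w(2\|x\|_2^2-w)$. By Step 2, $w\to\|x\|_2^2$ as $\varepsilon\to0$, uniformly for $x\in\Omega_0$ and $t\in D$. Letting $\Omega_0$ and $D$ increase proves the proposition.
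\end{proof}

\subsection{Uniqueness}
We use the following theorem of Haagerup \cite[Theorem 2.3]{Ha}. For $l\in\mathbb N$ and $\varepsilon>0$ there is $\delta>0$ with the following property. Let $\zeta_i,\eta_i$, $i\le l$, be unit vectors in a normal Hilbert bimodule over a von Neumann algebra $N$. Suppose that a family $a_j\in N$ satisfies
\[
\sum a_j^*a_j=\sum a_ja_j^*=1,\qquad\sum_j\|a_j\zeta_i-\eta_ia_j\|^2<\delta .
\]
Then $\|u\zeta_i-\eta_iu\|<\varepsilon$ for some $u\in U(N)$ and all $i$.

If $N$ is properly infinite, then, with a smaller $\delta$, the two equalities may be weakened to
\begin{equation}\label{almost}
\sum a_j^*a_j\le1,\qquad\sum a_ja_j^*\le1,\qquad\sum_j\|a_j\zeta_i\|^2>1-\delta .
\end{equation}
To see this, shrink the $a_j$ slightly, so that the defects $d_1=1-\sum a_j^*a_j$ and $d_2=1-\sum a_ja_j^*$ are invertible. For isometries $s_1,\dots,s_m$ with orthogonal ranges and a positive $d$, the elements $b_j=m^{-1/2}s_jd^{1/2}$ satisfy $\sum b_j^*b_j=d$ and $\|\sum b_jb_j^*\|\le\|d\|/m$. Use such families and their adjoints alternately, each time removing half of one defect and at most half of the other. This yields a family with $\sum b^*b=d_1$ and $\sum bb^*=d_2$. Adding it changes the error by at most $2\langle d_1\zeta_i,\zeta_i\rangle+2\langle\eta_id_2,\eta_i\rangle$, which is small.

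\begin{prop}\label{unique}
Let $N$ be properly infinite and $K$ coarse. If $(\xi_n)$ and $(\xi_n')$ are asymptotically isometric sequences in $K$, there are $u_n\in U(N)$ with $\|u_n(I_{\xi_n'}\zeta)-(I_{\xi_n}\zeta)u_n\|\to0$ for all $\zeta\in X_M$.
\end{prop}
\begin{proof}
\textbf{Step 1.} The algebra $\cP$ is injective. Indeed, $\cQ$ is injective, and averaging over $U(M)$ (property P, \cite{Co}) and then over $H$ gives a conditional expectation of $\cQ$ onto $\cP$. So $\cP$ is hyperfinite, and some net of convex combinations $T$ of maps $\Ad u$, $u\in U(\cP)$, converges pointwise $\sigma$-weakly to an expectation of $\cQ$ onto $\cP'\cap\cQ=M$.

If $\omega\in\cQ_*$ vanishes on $M$, then $\omega\circ T\to0$ weakly, and Mazur's theorem gives convex combinations of small norm. A normal functional on $M$ has a normal extension of almost the same norm. Hence
\begin{equation}\label{dixmier}
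\inf_T\|\omega\circ T\|=\|\omega|_M\|\qquad(\omega\in\cQ_*).
\end{equation}

\textbf{Step 2.} It suffices to treat finitely many unit vectors $\zeta=x\oti f$, with $x\in M\cap L^2(M)$, $\|x\|\le1$ and $f\in C_c(H)$. Given $\varepsilon>0$, choose a projection $e\in M$ of finite trace such that
\[
\|(1-e)x\|_2+\|x(1-\alpha_s(e))\|_2<\varepsilon\qquad(s\in\operatorname{supp}f)
\]
for each of them. Put $\xi=\xi_n$ and $\xi'=\xi'_n$, with operators $V$ and $V'$. On $M$, the vector functional of $e\xi$ is dominated by $\tau(e\cdot e)$, and its distance from it is $\tau(e)-\|e\xi\|^2$. This tends to $0$, and the same holds for $\xi'$.

By \eqref{dixmier}, for large $n$ there are unitaries $w_1,\dots,w_m\in\cP$ and convex coefficients $r_i$ such that the rows
\[
A=(r_i^{1/2}w_ieV)_i,\qquad A'=(r_i^{1/2}w_ieV')_i
\]
satisfy $\|h-h'\|_1<\varepsilon^2$, where $h=AA^*$ and $h'=A'A'^*$. Put
\[
D=(h'-h)_+^{1/2},\qquad D'=(h-h')_+^{1/2},\qquad k=h+D^2=h'+D'^2 ,
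\]
and define
\[
a=(a_{ij})=A^*k^{-1/2}A'\in M_m(N).
\]
Since $h,h'\le k$, we have $a^*a\le A'^*A'$ and $aa^*\le A^*A$. The difference $A'^*A'-a^*a$ equals $A'^*k^{-1/2}D^2k^{-1/2}A'$, whose trace is at most $\Tr(D^2)<\varepsilon^2$. Summing the diagonal entries, we get
\begin{equation}\label{marginal}
\sum a_{ij}a_{ij}^*\le1,\qquad\sum a_{ij}^*a_{ij}\le V'^*eV'\le1,\qquad\Bigl\|V'^*eV'-\sum a_{ij}^*a_{ij}\Bigr\|_1<\varepsilon^2 .
\end{equation}

\textbf{Step 3.} Fix $x$ and $s\in\operatorname{supp}f$. Put $y=I_\xi(s)x$ and $y'=I_{\xi'}(s)x$, which are contractions in $N$, and
\[
d_n(s)=(\|x\|_2^2-\|y\|_2^2)^{1/2}+(\|x\|_2^2-\|y'\|_2^2)^{1/2}.
\]
Then $\int|f|^2d_n^2\,ds\to0$. Consider the row $B=(A,A',D,D')$ and the operator $Z=\diag(y\oti1_m,\,y'\oti1_m,\,0,\,0)$ on its domain.

The $w_i$ commute with $M$ and $U$. So the $A$-blocks of $xB_s-BZ$ and $ZB_s^*-B^*x$ have $2$-norms
\[
\|x\alpha_s(e)\xi_s-e\xi y\|,\qquad\|\alpha_s(e)\xi_sy^*-x^*e\xi\| .
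\]
By \eqref{defect}, both are at most $\varepsilon+d_n(s)$. The same holds for the $A'$-blocks. The remaining blocks have $2$-norms at most $(1+\chi(s)^{1/2})\varepsilon$. Hence the operators
\[
\Sigma=\begin{pmatrix}0&B\\B^*&0\end{pmatrix},\qquad W=\begin{pmatrix}x&0\\0&Z\end{pmatrix}
\]
satisfy $\|W\Sigma_s-\Sigma W\|_2=O(\varepsilon+d_n(s))$, with a constant depending only on $\operatorname{supp}f$.

The absolute value is 1-Lipschitz, so the joint spectral theorem for left multiplication by $\Sigma$ and right multiplication by $\Sigma_s$ gives
\[
\|W|\Sigma|_s-|\Sigma|W\|_2\le\|W\Sigma_s-\Sigma W\|_2 .
\]
Now $BB^*=2k$, so $|B|=B^*(2k)^{-1/2}B$, and its $(A,A')$-block is $a/\sqrt2$. Therefore
\[
\Bigl(\sum_{i,j}\|y\beta_s(a_{ij})-a_{ij}y'\|_2^2\Bigr)^{1/2}=O(\varepsilon+d_n(s)).
\]
Moreover, \eqref{marginal} and \eqref{defect} give
\[
\sum\|a_{ij}y'\|_2^2\ge\|e\xi'y'\|^2-\varepsilon^2,\qquad\|e\xi'y'\|\ge\|x\|_2-\varepsilon-2d_n(s).
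\]
Integrating against $|f|^2$, we see that $\sum\|(I_\xi\zeta)a_{ij}-a_{ij}(I_{\xi'}\zeta)\|^2$ is small and that \eqref{almost} holds for the vectors $I_{\xi'}\zeta$. The norms of $I_\xi\zeta$ and $I_{\xi'}\zeta$ tend to $1$. Haagerup's theorem in $X_N$ and a diagonal argument finish the proof.
\end{proof}

\subsection{Intertwining}\leavevmode

\noindent$\bullet$ \textit{Proof of Theorem \ref{stable}.}
Replace $M$ and $N$ by their tensor products with $R_{0,1}$. By Lemma \ref{coarse}, choose a $\kappa$-admissible $C=C^{\kappa'}$. Both $C\oti_N\ov C$ and $\ov C\oti_MC$ embed in coarse bimodules. By construction $C$ is of the form $K\oti L^2(R_{0,1})$ as in Proposition \ref{exist}, and so is $\ov C$. Thus both contain asymptotically isometric sequences.

If $(\xi_n)$ is such a sequence in $C$, then $I_{\xi_n\oti\bar\xi_n}\to1$ by \eqref{rules}. Comparing with this sequence in Proposition \ref{unique}, we obtain the following statement.

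\smallskip
\emph{For a finite $F\subset X_M$ and $\varepsilon>0$, there are a finite $F'\subset X_M$ and $\delta>0$ with this property: if $\xi\in C$ is contractive and $\|I_\xi\zeta\|>\|\zeta\|-\delta$ on $F'$, then there are contractive $\eta\in\ov C$ with $\|I_\eta I_\xi\zeta-\zeta\|<\varepsilon$ on $F$, and $I_\eta$ can be taken as nearly isometric as we like on any given finite set.}
\smallskip

Indeed, choose $\eta$ nearly isometric also on $I_\xi F'$, apply Proposition \ref{unique} to $\xi\oti\eta$, and replace $\eta$ by $\eta u$. The statement also holds with $M$ and $N$ exchanged.

Applying the two statements alternately, we construct $I_n=I_{\xi_n}$ and $J_n=I_{\eta_n}$, and increasing finite sets $F_n\subset X_M$ and $G_n\subset X_N$ with dense unions, such that $G_n\supset I_nF_n$, $F_{n+1}\supset J_nG_n$, and
\[
\|J_nI_n\zeta-\zeta\|<2^{-n}\quad(\zeta\in F_n),\qquad\|I_{n+1}J_n\zeta-\zeta\|<2^{-n}\quad(\zeta\in G_n).
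\]
All these maps are contractions, so $\|I_{n+1}\zeta-I_n\zeta\|<2^{1-n}$ on $F_n$, and similarly for $J_n$. Hence $I_n$ converges strongly to a unitary $I$, and $J_n$ to $I^*$.

Write $L_n=L_{\xi_n}$ and $R_n=R_{\xi_n}$. Since $\|L_n\zeta-R_nI_n\zeta\|^2\le\|\zeta\|^2-\|I_n\zeta\|^2$ and $L_n$ is $Q_M$-linear,
\[
\Phi(b):=IbI^*=\lim_nR_n^*bR_n\quad\text{strongly, for }b\in P_M .
\]
The operator $R_n^*bR_n$ lies in $N$ for $b\in M$, and in $N\lambda_s$ for $b=\lambda_s$. The same argument applies to $I^*$. So $\Phi$ maps $M$ onto $N$ and $\lambda_s$ to $v_s\lambda_s$, where $v$ is a cocycle. Lower semicontinuity gives $\tau\circ\Phi\le\tau$, and equality follows by symmetry. Finally, admissibility gives $I_nz=\kappa(z)I_n$ for $z\in\cZ_M$, so $\Phi$ extends $\kappa$. \hfill$\Box$

\medskip
Let $\Phi$ be a unital normal endomorphism of $P_M$ with $\Phi(M)\subset M$, $\Phi(\lambda_s)=v_s\lambda_s$ for some $v_s\in M$, and $\tau\circ\Phi=r\tau$ on $M$. Define $\wh\Phi$ on $X_M$ by $(\wh\Phi\zeta)(s)=\Phi(\zeta(s))v_s$. It is $r^{1/2}$ times an isometry.

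\begin{cor}\label{inner}
Let $M$ be properly infinite. Let $\Phi_n$ be such endomorphisms, equal to the identity on $\cZ_M$, with $r_n\le1$ and $r_n\to1$. Then there are $u_n\in U(M)$ with $u_n(\wh\Phi_n\zeta)u_n^*\to\zeta$ for all $\zeta\in X_M$.
\end{cor}
\begin{proof}
Let $K_n$ be $L^2(M)$ with the left action $\Phi_n$ and the representation $v_sU_s$. It is $\id$-admissible. Projections $e$ of finite trace are contractive vectors, and $I_e\to\wh\Phi_n$ strongly as $e\uparrow1$.

Let $C=C^{\id}\oti L^2(R_{0,1})$, an $M$-$(M\oti R_{0,1})$ bimodule. By Lemma \ref{coarse}, $C\oti\ov C$ embeds in an infinite multiple $\cK$ of some $C^{\kappa}$. By Proposition \ref{exist}, $\cK$ contains contractive vectors $\eta_m$ with $I_{\eta_m}\to1$. Each $K_n\oti_M\cK$ embeds in $\cK$. For suitable $e_n$ and $m_n$ we have $I_{e_n\oti\eta_{m_n}}-\wh\Phi_n\to0$ strongly. Apply Proposition \ref{unique} to $(e_n\oti\eta_{m_n})$ and $(\eta_n)$.
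\end{proof}

\section{Structure of the relative commutant}\label{structure}
From now on $H$ is abelian.

\subsection{Twisting}
\begin{lem}\label{cocycle}
Every continuous alternating bicharacter $c$ on an abelian group $S$ is the commutator of a central extension of $S$ by $\T$.
\end{lem}
\begin{proof}
Write $S=\R^n\times S_0$, where $S_0$ has a compact open subgroup. On $\R^n$ use the cocycle $c(x/2,y)$. For the mixed part use $c(x,y)$ with $x\in\R^n$ and $y\in S_0$.

On $S_0$, the map induced by $c$ from a compact open subgroup to its discrete dual has an open kernel $S_1$, and $c=1$ on $S_1\times S_1$. As an abstract group, $S_0$ has a central extension with commutator $c$. The preimage of $S_1$ is abelian, hence abstractly $\T\times S_1$. Declare it open, with the product topology. Conjugations are continuous on it because $c$ is continuous. So the extension is a locally compact group.
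\end{proof}

A Borel 2-cocycle with trivial commutator is a coboundary \cite{Kl}. The fixed algebra of the antidiagonal action of $\wh S$ on $L_\sigma(S)\oti L_{\sigma'}(S)$ is $L_{\sigma\sigma'}(S)$, and $L_1(S)=L^\infty(\wh S)$. Hence
\begin{equation}\label{twist}
(B^\sigma)^{\sigma'}\cong B^{\sigma\sigma'},\qquad B^\sigma\cong B\quad\text{if $\sigma$ has trivial commutator}.
\end{equation}
In particular twisting is invertible. It therefore preserves ergodicity and the kernel of the action.

\subsection{Isotropy and commutativity}\leavevmode

\noindent$\bullet$ \textit{Proof of Theorem \ref{struct}(1).}
Put $\cZ=\cZ_M$. Its $\wh H$-fixed algebra is $Z(M)$, so $E$ acts ergodically on $\cZ$. Thus the Arveson spectrum $S$ equals the Connes spectrum and is a closed subgroup, and the kernel of the action is $S^\perp$ \cite[Chapter XI]{Ta}.

A unitary representation $u$ of $E=\wh E$ has a spectral measure $e_u$ on $E$. Put $z^u=\int\vt_a(z)\oti de_u(a)$. Take the representations $u_x=\lambda_{t_x}$ and $w_x=p_x$ on $L^2(H)$, so that $u_xw_y=\ov{p_y(t_x)}\,w_yu_x$. Then $z^u=\delta(z)$, while $z^w$ is the function $s\mapsto\gamma_s(z)$. For $z\in\cZ$, the latter commutes with $M\oti1$ and with all $\lambda_s\oti\lambda_s$, hence with $\delta(P_M)$. So
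\begin{equation}\label{braided}
[z_1^u,z_2^w]=0\qquad(z_1,z_2\in\cZ).
\end{equation}

Fix $x=(t,p)\in S$. Take $z_n\in\cZ$ of norm one whose spectra shrink to $\{x\}$. Then $\|\vt_a(z_n)-\langle a,x\rangle z_n\|\to0$ uniformly for $a$ in compact sets.

\textbf{Step 1: $p(t)=1$.} For each $f\in L^2(H)$, the operator $z_n^u-z_n\oti u_x$ tends to $0$ in norm on $X_M\oti f$. The same holds for $(z_n^*)^w-z_n^*\oti w_x^*$. Since $u_xw_x^*=p(t)w_x^*u_x$, \eqref{braided} gives $\|p(t)z_nz_n^*-z_n^*z_n\|\to0$. Both products are positive of norm one, so $p(t)=1$.

\textbf{Step 2: $\chi(t)=1$.} Let $T\colon P_M\to M$ be the canonical operator valued weight. The modular group $\varsigma$ of $\tau\circ T$ is $\varsigma_r=\wh\alpha_{\chi^{ir}}$, and we write $\Lambda$ for its GNS map. If $T(b^*b)$ is bounded, let $[b]\colon L^2(M)\to X_M$ be the map $y\mapsto\Lambda(by)$. Then $\|[b\lambda_s]\|=\|[b]\|$. Since $\cZ$ commutes with $M$,
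\[
\|[bz]\|\le\|\varsigma_{i/2}(z)\|\,\|[b]\|\qquad\text{for analytic }z\in\cZ .
\]
Write $[f]=[\lambda(f)]$. In the picture (b) of \S3.1 this is the map $y\mapsto f\oti y$.

Take a unit vector $f=f_1*f_2$ with $f_i\in C_c(H)$, and put $z_{n,s}=\gamma_s(z_n)-p(s)z_n$. The spectra of these elements lie in a fixed compact set. So $z_{n,s}$ and $\varsigma_{i/2}(z_{n,s})$ tend to $0$ in norm, uniformly for $s$ in compact sets. Therefore
\begin{align*}
[\lambda(f)z_n]&=\lambda(f_1)z_n[pf_2]+\int f_2(s)\,[\lambda(f_1)z_{n,s}\lambda_s]\,ds\\
&=z_n[pf]+o(1).
\end{align*}
With $g=pf$ we obtain
\begin{equation}\label{upper}
\limsup\|z_n[g]\|\le\lim\|\varsigma_{i/2}(z_n)\|=\chi(t)^{-1/2}.
\end{equation}
This remains true if each $z_n$ is replaced by a $\vt$-translate.

In the picture (b), $\vt_a$ is implemented by the Weyl operator $W_a=\lambda_{t_a}p_a$ on $L^2(H)$. Let $e_a$ be the projection onto $\mathbb CW_ag$, and normalize the Haar measure of $E$ by $\int e_a\,da=1$. The Moyal identity, which is checked on Weyl operators, says that
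\[
\int e_abe_a\,da=\int|\langle W_ag,g\rangle|^2\,W_abW_a^*\,da ,
\]
where $|\langle W_ag,g\rangle|^2da$ is a probability measure. For $b=z_n^*z_n$, the right side is $b+o(1)$ in norm. The left side has norm at most $\sup_a\|\vt_a(z_n)[g]\|^2$. So we may translate the $z_n$ to get $\|z_n[g]\|\to1$. By \eqref{upper}, $\chi(t)\le1$ on the group $S$, and hence $\chi(t)=1$.

\textbf{Step 3: $\cZ^\sigma$ is commutative.} We may now regard $u$ and $w$ as representations of $S$. By the choice of $\sigma$, the operators $v_x\oti\bar u_x$ and $v_y\oti\bar w_y$ commute. So \eqref{braided} holds for $L_\sigma(S)$, with $\bar u$ and $\bar w$ in place of $u$ and $w$. Take the tensor product of the two relations.

On $\cZ^\sigma$ we have $\vt_k\oti\vt_l=\vt_{kl}\oti\id$. It follows that $d_1^{u\oti\bar u}$ commutes with $d_2^{w\oti\bar w}$ for $d_1,d_2\in\cZ^\sigma$. But the representations $u\oti\bar u$ and $w\oti\bar w$ commute with each other. Let $(k,l)$ be a point in the support of their joint spectral measure. By continuity, $\vt_k(d_1)$ commutes with $\vt_l(d_2)$ for all $d_1$ and $d_2$. Thus $\cZ^\sigma$ is commutative.

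By \eqref{twist}, the action of $\wh S$ on $\cZ^\sigma$ is faithful and ergodic, and it determines $(\cZ,\vt)$. \hfill$\Box$

\medskip
For a core system, $\cZ^{\wh H}=Z(\wt M)$ has its spectrum in $S\cap\wh H$, where $c=1$. So $L^\infty(Y)^{\wh H}\cong Z(\wt M)$. The action of $H$ on this algebra is the flow of weights together with the Connes--Takesaki module.

\subsection{Model actions}\leavevmode

\noindent$\bullet$ \textit{Proof of Theorem \ref{struct}(2).}
Let $B_Y$ be the core of $L^\infty(Y)\oti R_\infty$. Its centre is $L^\infty(Y)$. The action of $\wh S$ on $Y$ extends canonically to a trace preserving action on $B_Y$ which commutes with $\theta$. Let $H$ act on $B=B_Y\oti L_\sigma(S)$ by
\[
\alpha_s(b\oti v_x)=p_x(s)\,\theta_{-\log\chi(s)}(b)\oti v_x .
\]
This scales the trace by $\chi$. In $P_0=B\rtimes H$ the unitaries $z_x=v_x\lambda_{t_x}$ commute with $B$, because $\chi(t_x)=1$ and $v_xv_yv_x^*=\ov{p_y(t_x)}\,v_y$. They satisfy $z_xz_y=c(x,y)\sigma(x,y)z_{x+y}$ and $\vt_a(z_x)=\langle a,x\rangle z_x$.

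Put $\Gamma=\wh S\times\wh H$, and define $\pi\colon\Gamma\to\wh S$ by $\pi(k,q)(x)=k(x)q(t_x)$. Let $(k,q)$ act on $B_Y$ through $\pi(k,q)^{-1}$ and on $L_\sigma(S)$ by $\vt_k$. This action on $B$ preserves the trace and commutes with $\alpha$. Extend it to $P_0$ by $\lambda_s\mapsto q(s)\lambda_s$.

Choose a strictly outer action of $\Gamma$ on $R$ \cite{Va}, and put
\[
M=(B\oti R)\rtimes\Gamma .
\]
Extend $\alpha$ to $M$, trivially on $R$ and by $\lambda_{(k,q)}\mapsto\ov{q(s)}\lambda_{(k,q)}$. Then $M$ is a properly infinite injective system, and $P_M=(P_0\oti R)\rtimes\Gamma$.

We claim that $R'\cap P_M=P_0$. Embed $P_M$ diagonally in $(P_0\rtimes\Gamma)\oti(R\rtimes\Gamma)$. By strict outerness, an element commuting with $R$ is sent into the first leg. It is therefore fixed by the dual action of $\wh\Gamma$, so it lies in $R'\cap(P_0\oti R)=P_0$. The claim follows, and it gives $\cZ_M=(B'\cap P_0)^\Gamma$.

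The algebra $P_0$ is a twisted crossed product of $B_Y$ by $S\times H$. The group $\ker\pi$ acts on it by the dual action, and is the annihilator of the closed subgroup $\{(x,t_x)\mid x\in S\}$. Its fixed algebra is thus $B_Y\oti\{z_x\}''=B_Y\oti L_{c\sigma}(S)$. The commutant of $B$ in this algebra is $L^\infty(Y)\oti L_{c\sigma}(S)$. Taking fixed points under $\Gamma/\ker\pi=\wh S$, we get
\[
\cZ_M=L^\infty(Y)^{c\sigma},
\]
compatibly with $\vt$. The cocycle $c\sigma^2$ has trivial commutator, so $\cZ_M^\sigma\cong L^\infty(Y)$ by \eqref{twist}. In particular $\vt$ is ergodic on $\cZ_M$, so $M$ is centrally ergodic, and its datum is $(S,Y)$. \hfill$\Box$

\section{Splitting off the trivial action}\label{split}
Call a bounded sequence $(y_n)$ in $M$ \emph{invariant central} if $\|y_n\zeta-\zeta y_n\|\to0$ for all $\zeta\in X_M$. Such a sequence is centralizing in $P_M$, hence in $M$. Moreover $\alpha_s(y_n)-y_n\to0$ strongly$^*$, uniformly on compact sets, because the vectors $\lambda_s^*\zeta$ then range over a compact set. So it defines a fixed element of the equicontinuous asymptotic centralizer $M_{\omega,\alpha}$. By Szab\'o and Wouters \cite[Theorem B]{SW}, $\alpha\sim\alpha\oti\id_R$ as soon as $R$ embeds unitally in the fixed algebra of $M_{\omega,\alpha}$.

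\medskip
\noindent$\bullet$ \textit{Proof of Theorem \ref{absorb}.}
It suffices to find invariant central sequences of unitaries $(U_n)$ and $(V_n)$ whose group commutator tends to a scalar different from $1$. Indeed, they generate an algebra with no one dimensional representation. Rapidly increasing subsequences give infinitely many commuting algebras of this kind in the fixed algebra of $M_{\omega,\alpha}$. These generate a finite von Neumann algebra with no type I summand, which contains $R$ unitally.

Recall that $\vt_a$ is the identity on $\cZ_M$ for $a\in S^\perp$, and that $\tau\circ\vt_a=\chi(a)\tau$ on $M$.

\textbf{Case 1: $\chi$ is nontrivial on $S^\perp$.} Take $a\in S^\perp$ with $\chi(a)<1$. Let $k_n$ be the largest even integer not exceeding $\chi(a)^{-n}$, for $n$ large. Choose isometries $s_1,\dots,s_{k_n}\in M^\alpha$ with $\sum s_is_i^*=1$, and put
\[
\Phi_n(b)=\sum_is_i\vt_a^n(b)s_i^* .
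\]
These endomorphisms satisfy the hypotheses of Corollary \ref{inner}, with $r_n=k_n\chi(a)^n$. Let $u_n$ be the unitaries it provides. The matrix algebra spanned by the $u_ns_is_j^*u_n^*$ commutes with the vectors $u_n(\wh\Phi_n\zeta)u_n^*$, which tend to $\zeta$. So any bounded sequence chosen from these matrix algebras is invariant central. As $k_n$ is even, we can choose anticommuting unitaries.

\textbf{Case 2: $\chi=1$ on $S^\perp$.} Since $S^\perp\not\subset S=S^{\perp\perp}$, there are $a,b\in S^\perp$ with $\langle a,b\rangle\ne1$. Put $a_1=a_3=a$ and $a_2=a_4=b$, and write $a_i=(t_i,p_i)$. By Corollary \ref{inner} there are unitaries $w_i^n\in M$ with $\Ad w_i^n\to\vt_{a_i}$ in $\Aut(P_M)$. Then, strongly$^*$,
\[
\vt_{a_j}(w_i^n)\,w_i^{n*}=\lambda_{t_j}\,w_i^n\lambda_{t_j}^*w_i^{n*}\longrightarrow\ov{p_i(t_j)} .
\]
Pass to subsequences successively for $j=2,3,4$, so that $w_j^n$ approximates $\vt_{a_j}$ well on $w_i^n$ for $i<j$. We obtain
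\[
w_j^nw_i^nw_j^{n*}w_i^{n*}\longrightarrow\ov{p_i(t_j)}\qquad(i<j).
\]
Conjugation by the sequences $(w_i^n)$ preserves strong$^*$ convergence, because $\Ad w_i^n$ converges. So, modulo sequences tending to $1$, they generate a group in which commutators are scalar and bimultiplicative.

Put $U_n=w_1^{n*}w_3^n$ and $V_n=w_2^{n*}w_4^n$. These are invariant central, since $\Ad U_n$ and $\Ad V_n$ tend to the identity in $\Aut(P_M)$. The contributions of the pairs $(4,1)$ and $(4,3)$ to their commutator cancel. The pairs $(2,1)$ and $(3,2)$ leave
\[
V_nU_nV_n^*U_n^*\longrightarrow\ov{p_a(t_b)\,p_b(t_a)}=\ov{\langle a,b\rangle}\ne1 .
\]
This completes the proof. \hfill$\Box$

\end{document}
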